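# Dynamic Griffith fracture along a straight path: existence and uniqueness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a crack growing along a straight path in a bounded elastic body, in antiplane shear or plane strain, with the motion of the tip unknown. For all finite-energy data there is exactly one energy-balanced evolution of maximal dissipation. It exists until the tip reaches the end of the path, and it satisfies Griffith's criterion. For regular compatible data, Griffith's criterion alone determines the evolution. For general finite-energy data it does not.

## 1. The problem and the results

### Setting

Write $z=(x,y)$. The displacement $u$ takes values in $\mathbb R^d$, and the density and shear modulus are $1$. We treat two cases.

- **Antiplane shear:** $d=1$, $\sigma(Z)=Z$, and $c=q=1$.
- **Plane strain:** $d=2$ and $\sigma(Z)=\lambda(\operatorname{tr}Z)I+Z+Z^T$ with $\lambda>0$. Here $q=(\lambda+2)^{-1/2}$, and $c\in(0,1)$ is the Rayleigh speed.

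Put $W(Z)=\frac12\sigma(Z):Z$ and $e=\frac12|u_t|^2+W(\nabla u)$. The energy is $E(t)=\int e\,dz$.

Let $\Omega$ be a bounded Lipschitz domain containing $\Gamma=(a,b)\times\{0\}$. Assume that $\Omega\setminus\Gamma$ is a finite union of Lipschitz domains, so that Korn's inequality holds there. Fix a Borel set $\partial_D\Omega\subset\partial\Omega$. Write $[u]=u^+-u^-$ for the jump across $\Gamma$, and set
$$\mathcal X_l=\{u\in H^1(\Omega\setminus\Gamma):\ [u]=0\text{ for }x>l,\ u=0\text{ on }\partial_D\Omega\}.$$
The data are $\ell_0\in(a,b)$, $u_0\in\mathcal X_{\ell_0}$, $u_1\in L^2(\Omega)$, $f\in L^2_{\rm loc}([0,\infty);L^2(\Omega))$, and a continuous toughness $\kappa:(a,b)\to(0,\infty)$.

A tip motion $\ell$ with values in $(a,b)$ is *admissible* if it is Lipschitz and $0\le\dot\ell\le c$. Given such an $\ell$ with $\ell(0)=\ell_0$, a *weak solution* is a function $u\in H^1((0,T)\times(\Omega\setminus\Gamma))$ with $u(t)\in\mathcal X_{\ell(t)}$ for a.e. $t$, such that $u(0)=u_0$ and
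$$\iint\big(-u_t\cdot\psi_t+\sigma(\nabla u):\nabla\psi-f\cdot\psi\big)=\int u_1\cdot\psi(0)$$
for all $\psi$ in the same space with $\psi(T)=0$. The crack faces are thus traction free. As usual in this model, contact between them is ignored.

The *energy release rate* $G$ is defined by the domain form of the dynamic $J$-integral. With $\Omega'=\Omega\cap\{a<x<b\}$, we require for all $\theta\in C_c^\infty((0,T)\times\Omega')$ that
$$\begin{aligned}J(\theta)&:=\iint\Big(-\theta_t\,u_t\cdot u_x+u_x\cdot\sigma(\nabla u)\nabla\theta+\theta_x\big(\tfrac12|u_t|^2-W\big)-\theta f\cdot u_x\Big)\\&=\int G(t)\,\theta(t,\ell(t),0)\,dt.\end{aligned}\tag{1}$$
The existence of such a function $G$ is part of Theorem 1.

An evolution $(u,\ell)$ is *balanced* if
$$E(t)+\int_{\ell_0}^{\ell(t)}\kappa\,dx=E(0)+\int_0^t(f,u_t)\qquad\text{for all }t.\tag{2}$$
It satisfies *Griffith's criterion* if
$$0\le\dot\ell<c,\qquad G\le\kappa(\ell),\qquad\dot\ell\,(G-\kappa(\ell))=0\qquad\text{a.e.}\tag{3}$$

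A crack at rest is always balanced. Larsen [13] therefore proposed a maximal dissipation principle, which we use in a strong form. A balanced evolution is *maximal* if, for every $t_0$, every balanced motion $\hat\ell$ that equals $\ell$ on $[0,t_0]$ satisfies $\hat\ell\le\ell$ on a right neighbourhood of $t_0$.

### Previous results

**Unbounded media.** For a semi-infinite crack, Kostrov [12], Eshelby [9] and Freund [10] found explicit solutions with nonuniform tip speed. These give the classical product formula for $G$ and an equation of motion for the tip; see also Slepyan [16]. Herrero, Oleaga and Velázquez [11] treated the scalar whole-plane problem rigorously for prescribed motion.

**Prescribed motion in a bounded body.** Dal Maso and Larsen [4] proved existence for arbitrary growing cracks. Uniqueness was proved for smoother motions under a speed bound in [14, 8, 1]. The energy identity was proved for $C^{3,1}$ antiplane motions in [2].

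**Unknown motion in a bounded body.** The best existence theorems I know are due to Dal Maso, Larsen and Toader [5, 6], with a viscoelastic extension by Cianci [3]. They allow curved paths, and in [6, 3] the path is unknown. However, they restrict the motion to be piecewise $C^{3,1}$, with a priori bounds on the speed and its derivatives. They obtain maximality only within that class and up to a threshold $\eta>0$, and they do not obtain $G\le\kappa$. Existence and uniqueness under the full criterion are known for one-dimensional debonding [7, 15].

### New results

For a prescribed straight path we remove these restrictions.

**Theorem 1.** For every admissible $\ell$ on $[0,T]$ there is exactly one weak solution. It lies in $C([0,T];H^1(\Omega\setminus\Gamma))\cap C^1([0,T];L^2)$, it satisfies (1) for a nonnegative $G\in L^1(0,T)$, and
$$E(t)+\int_0^tG\dot\ell=E(0)+\int_0^t(f,u_t)\qquad\text{for all }t.\tag{4}$$

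Call an evolution on $[0,T_*)$ *complete* if $T_*=\infty$, or if $\ell(t)\to b$ as $t\uparrow T_*$.

**Theorem 2.** For all data as above there is exactly one complete maximal balanced evolution. It satisfies Griffith's criterion.

**Theorem 3.** Let $\kappa$ be locally Lipschitz, $u_1\in\mathcal X_{\ell_0}$, and $f\in H^1((0,T)\times\Omega)$ for all $T$. Suppose that some $f_0\in L^2$ satisfies $\int\sigma(\nabla u_0):\nabla\psi=\int f_0\cdot\psi$ for all $\psi\in\mathcal X_{\ell_0}$. Suppose also that the static energy release rate
$$G_0=\int\big(\partial_xu_0\cdot\sigma(\nabla u_0)\nabla\theta-\theta_xW(\nabla u_0)-\theta f_0\cdot\partial_xu_0\big)\tag{5}$$
is at most $\kappa(\ell_0)$, where $\theta\in C_c^\infty(\Omega')$ and $\theta(\ell_0,0)=1$. Then every evolution satisfying (3) is a restriction of the one in Theorem 2. Moreover $\ell\in H^2_{\rm loc}([0,T_*))$, and $\dot\ell<c$ everywhere.

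The hypotheses on the initial data hold, for example, when $u_0=u_1=0$.

**Theorem 4.** For $d=1$, constant $\kappa$, $f=0$ and $u_0=0$, there is $u_1\in L^2$ for which two different evolutions satisfy (2) and (3).

### Method

Riva and Nardini [15], building on [7], solve damped debonding as follows. They put the term that cannot be handled explicitly into the forcing of a Duhamel formula. Then $G$ is a function of the speed times the square of an incoming amplitude, obtained by integrating along the characteristic that reaches the front from behind. Griffith's criterion becomes an ODE, which they solve for finite-energy data.

We follow this scheme. The outer boundary goes into the forcing. The operators $\partial_t\pm\partial_x$ are replaced by the classical Wiener–Hopf factors of [10, 12, 16].

The new difficulty is that the amplitude $H(t,x)$ is a rough function of two variables. The main step is an estimate for its trace that is uniform over all admissible curves (Corollary 9). This gives a meaning to the ODE and allows Perron's method to solve it.

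## 2. Standard facts

The following lemma also holds for $\Omega=\mathbb R^2$ and $\Gamma=\mathbb R\times\{0\}$. Fix $c_*\ge1$ such that $|u_t\cdot\sigma(\nabla u)n|\le c_*e$ for all unit vectors $n$.

**Lemma 5.**

(a) For each admissible $\ell$ there is a weak solution such that $(u,u_t)$ is weakly continuous in $H^1\times L^2$ and $E(t)\le E(0)+\int_0^t(f,u_t)$ for all $t$.

(b) Let the tip stay in a closed segment $S$. Let $\omega\ge0$ be bounded and Lipschitz, with $\omega_t+c_*|\nabla\omega|\le0$. Assume that $\omega$ vanishes near $S$, or that the tip is at rest. Then every weak solution satisfies, for a.e. $t_1<t_2$,
$$\int\omega e\,\Big|_{t_2}\le\int\omega e\,\Big|_{t_1}+\int_{t_1}^{t_2}\!\!\int\omega f\cdot u_t.$$
The same holds for differences of solutions with tips in $S$ if $\omega$ vanishes near $S$.

*Proof.* For a fixed crack the classical theory gives a unique, strongly continuous solution with energy equality, in both time directions.

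For (a), approximate $\ell$ from above by nondecreasing step functions and solve successively on each step. The spaces $\mathcal X_l$ increase with $l$, so the energy equality persists. Test functions for $\ell$ are allowed in each approximate problem, so a weak limit is a solution. The functions $t\mapsto(u_t,\psi)$, for $\psi\in C_c^\infty(\Omega\setminus\Gamma)$, are equicontinuous along the approximation. This gives weak convergence at every time, and the inequality follows by lower semicontinuity.

For (b), the domain does not depend on time near the support of $\omega$. Mollify in time and test with $\omega u_t^\varepsilon$. ∎

In particular, disturbances spread at speed at most $c_*$.

We also use the classical Rayleigh inequality on each half-plane:
$$c^2\int_{\pm y>0}|u_x|^2\le2\int_{\pm y>0}W(\nabla u),\qquad u\in H^1.\tag{6}$$
It is trivial for $d=1$. For $d=2$ it expresses the following fact: at tangential frequency $k\ne0$, the traction-free Lamé operator on the half-line has essential spectrum $[k^2,\infty)$, and its only eigenvalue below $k^2$ is $c^2k^2$.

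## 3. The whole plane

In this section $\Omega=\mathbb R^2$ and $\Gamma=\mathbb R\times\{0\}$. Distributions in $(t,x)$ vanish for sufficiently negative $t$ and lie in $e^tH^{-N}(\mathbb R^2)$ for some $N$. We use the transform $\hat\varphi(s,k)=\iint e^{-st-ikx}\varphi$. Weighted Sobolev norms are computed on $\operatorname{Re}s=1$.

### 3.1 Factorization

Let $\mathcal P\varphi$ be the solution of the homogeneous equation in $\{y\neq0\}$ that has jump $\varphi$ and the same traction $\sigma e_2$ on both sides. Put
$$\alpha=\sqrt{k^2+q^2s^2},\quad\beta=\sqrt{k^2+s^2},\quad n=2k^2+s^2,\quad R=n^2-4k^2\alpha\beta.$$
The traction of $\mathcal P\varphi$ is $-\Lambda\varphi$, where $\Lambda$ is diagonal with entries
$$\Lambda_1=\frac\beta2\quad(d=1),\qquad\qquad\Lambda_1=\frac R{2s^2\beta},\quad\Lambda_2=\frac R{2s^2\alpha}\quad(d=2).$$
For $d=1$ this follows from $\hat u=\pm\frac12\hat\varphi e^{-\beta|y|}$. For $d=2$, the decaying solutions in $y>0$ are
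$$A(ik,-\alpha)e^{-\alpha y}-B(\beta,ik)e^{-\beta y},$$
with traction $(-2ik\alpha A+nB,\ nA+2ik\beta B)$. Set one traction component to zero and reflect to $y<0$ with the corresponding parity. The resulting symbol of $\mathcal P$ is holomorphic and polynomially bounded for $\operatorname{Re}s\ge1$, with values in $H^1_y$ on each side. Hence $\mathcal P$ is causal.

**Lemma 6.** There are $K>0$ and finite signed measures $\nu_j$ on $[q,1/c]$, of total mass $\frac12$, such that
$$\Lambda_j=\Lambda_j^+\Lambda_j^-,\qquad\Lambda_j^\pm=\sqrt K\exp\int\log(ps\pm ik)\,d\nu_j(p).$$
They have the following properties.

1. The function $\xi_j(p)=\nu_j((p,\infty))$ takes values in $[0,1]$, and $\xi_j\ge\frac12$ on a left neighbourhood of $1/c$.
2. If $\pm k\operatorname{Im}s\ge0$, then $|\Lambda_j^\pm|$ is comparable to $(|s|+|k|)^{1/2}$.
3. The kernels of $\Lambda^\pm$ and $(\Lambda^\pm)^{-1}$ are homogeneous tempered distributions supported in $C_\pm=\{t\ge0,\ ct\le\pm x\le t/q\}$. For $d=2$, the kernel of $\Lambda^+$ is supported in the smaller cone $\{0\le t\le x\le t/q\}$.

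*Proof.* For $d=1$ take $K=\frac12$ and $\nu_1=\frac12\delta_1$. The operators are multiples of $(\partial_t\pm\partial_x)^{1/2}$ and their inverses, and all claims are immediate.

For $d=2$, put $K=1-q^2$ and $w=s^2/k^2$. Then $R=k^4R_0(w)$, where
$$R_0(w)=(2+w)^2-4\sqrt{1+q^2w}\sqrt{1+w}$$
is holomorphic off $[-q^{-2},-1]$. For $q\le p\le1$ let
$$\vartheta(p)=\arg\Big((2p^2-1)^2+4ip^2\sqrt{(p^2-q^2)(1-p^2)}\Big)\in[0,\pi/2].$$
This function is Hölder continuous and absolutely continuous, and it vanishes at both endpoints. Define
$$Q(w)=\exp\Big(-\frac1\pi\int_q^1\frac{2pw\,\vartheta(p)}{1+p^2w}\,dp\Big).$$
By the Plemelj formulas, $Q$ and $1/Q$ are bounded and continuous up to each side of the cut. At $w=-p^{-2}\pm i0$, both $Q$ and $R_0$ have argument $\mp\vartheta(p)$.

Thus $R_0/(wQ)$ is entire and grows at most linearly. It equals $2K$ at $0$ and is negative at $-1$. Its zero in $(-1,0)$ is $-c^2$, by the definition of the Rayleigh speed. Hence $R_0=2Kw(1+w/c^2)Q$.

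Integrating by parts in the formula for $Q$ gives the factorization, with
$$\nu_1=\delta_{1/c}+\tfrac1\pi d\vartheta-\tfrac12\delta_1,\qquad\nu_2=\delta_{1/c}+\tfrac1\pi d\vartheta-\tfrac12\delta_q.$$
Property 1 follows. Property 2 holds because $|ps\pm ik|$ is then comparable to $|s|+|k|$, uniformly in $p$.

For property 3 we use the Paley–Wiener–Schwartz theorem for cones [17]. A function holomorphic in the tube over an open convex cone, and bounded polynomially in the variable and in the inverse distance to the boundary, is the Laplace transform of a tempered distribution supported in the dual cone.

With $\zeta=ik$, this applies to $\Lambda_j^\pm$ and its reciprocal on the tube where $\operatorname{Re}(ps\pm\zeta)>0$ for all $p\in[q,1/c]$. For the last claim, apply it to $\Lambda_j^+/(s/c+\zeta)$, which involves only $p\in[q,1]$. ∎

For $|v|<c$ define $\mu_j(v)=\exp\int\log(1-pv)\,d\nu_j$ and
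$$g_j(v)=\frac{\mu_j(v)}{2\mu_j(-v)}=\frac12\exp\Big(-\int_0^{1/c}\frac{2v\,\xi_j(p)}{1-p^2v^2}\,dp\Big).$$
By property 1, $g_j$ is smooth and positive, $g_j'<0$, $g_j(0)=\frac12$, and $g_j(v)\to0$ as $v\uparrow c$. Set $g_j(c)=0$ and
$$\mathcal G(v,h)=\sum_{j=1}^dg_j(v)h_j^2.$$

### 3.2 The representation formula

For $f\in C_c^\infty(\mathbb R^3)$, let $U$ be the causal solution in the uncracked plane, and let $\tau_0$ be its traction on $y=0$. Define the *incoming amplitude*
$$H=H[f]=(\Lambda^+)^{-1}\tau_0.$$
Both $e^{-t}\tau_0$ and $e^{-t}H$ are Schwartz functions. The map $f\mapsto H[f]$ is causal, commutes with $\partial_t$ and $\partial_x$, and does not involve the crack.

Given $\ell:\mathbb R\to\mathbb R$ with $|\dot\ell|\le c$, put $D=\{x<\ell(t)\}$ and $D'=\{x>\ell(t)\}$. Then
$$\overline D+C_-\subset\overline D,\qquad\overline{D'}+C_+\subset\overline{D'}.\tag{7}$$

**Lemma 7.** Let $\ell$ be admissible. Let $u$ be a causal weak solution with force $f\in C_c^\infty$, such that $e^{-t}u\in H^1$ on each side of $y=0$. Then $u$, its jump $\varphi$ and its traction $\tau$ are given by
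$$u=U+\mathcal P\varphi,\qquad\varphi=(\Lambda^-)^{-1}(1_DH),\qquad\tau=\Lambda^+(1_{D'}H).\tag{8}$$

*Proof.* We have $e^{-t}\varphi\in H^{1/2}$, with support in $\overline D$. The weak formulation shows that the two tractions agree, that $e^{-t}\tau\in H^{-1/2}$, and that $\tau$ is supported in $\overline{D'}$.

Taking transforms gives $u=U+\mathcal P\varphi$ and $\tau=\tau_0-\Lambda\varphi$. Therefore
$$H=(\Lambda^+)^{-1}\tau+\Lambda^-\varphi.$$
By Lemma 6(2), the transform of the first term is square integrable where $k\operatorname{Im}s\ge0$, and that of the second where $k\operatorname{Im}s\le0$. Since $\hat H\in L^2$, both terms lie in $e^tL^2$.

By (7) they are supported in $\overline{D'}$ and $\overline D$ respectively. These sets meet in a null set, so (8) follows. ∎

### 3.3 The flux into the tip

The next lemma also allows receding tips, which are needed for a duality argument in Section 6.

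**Lemma 8.** Let $f\in C_c^\infty$, and let $\ell$ be Lipschitz with $-c_0\le\dot\ell\le c$, where $0\le c_0<c$. Define $u$ by (8). Then $u$ has locally bounded energy and satisfies (1) with
$$G(t)=\mathcal G\big(\dot\ell(t),H(t,\ell(t))\big).\tag{9}$$
With $P=\int u_t\cdot u_x\,dz$, we have in the sense of distributions
$$\dot E=(f,u_t)-\dot\ell G,\qquad\dot P=(f,u_x)+G.\tag{10}$$

*Proof.* Let $\rho(t,x)$ be an even mollifier supported in the unit disc. A superscript $\varepsilon$ denotes convolution with $\varepsilon^{-2}\rho(\cdot/\varepsilon)$. All $(t,x)$-derivatives of $u^\varepsilon$ have finite energy. Integration by parts in the two half-planes gives
$$\dot E^\varepsilon=(f^\varepsilon,u_t^\varepsilon)-\int\tau^\varepsilon\cdot\varphi_t^\varepsilon\,dx,\qquad J^\varepsilon(\theta)=-\iint\theta\,\tau^\varepsilon\cdot\varphi_x^\varepsilon\,dx\,dt,\tag{11}$$
where $E^\varepsilon$ and $J^\varepsilon$ are formed from $u^\varepsilon$ and $f^\varepsilon$. The choice $\theta=\theta(t)$ is allowed. By (7), the boundary integrands vanish unless $x=\ell(t)+\varepsilon X$ with $|X|\le2$.

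We treat one component at a time and drop the index $j$. Put
$$M=\Lambda^+\rho,\qquad N=(\Lambda^-)^{-1}\rho,\qquad l_\varepsilon(r)=\frac{\ell(t)-\ell(t-\varepsilon r)}{\varepsilon}.$$
By homogeneity,
$$\begin{aligned}\varepsilon^{1/2}\tau^\varepsilon(t,x)&=\iint_{\eta<X+l_\varepsilon(r)}M(r,\eta)\,H(t-\varepsilon r,x-\varepsilon\eta)\,dr\,d\eta,\\\varepsilon^{1/2}\nabla_{t,x}\varphi^\varepsilon(t,x)&=\iint_{\eta>X+l_\varepsilon(r)}\nabla N(r,\eta)\,H(t-\varepsilon r,x-\varepsilon\eta)\,dr\,d\eta.\end{aligned}\tag{12}$$

*Domination.* Both $M$ and $N$ are smooth and vanish for $r<-1$. For $r\ge0$ we have $-c_0r\le l_\varepsilon(r)\le cr$.

On the support of $N$ we have $\eta\le2-cr$. Since $c_0<c$, the second integral in (12) is taken over a fixed bounded set.

For $d=2$, on the support of $M$ we have $\eta\ge r-2$. Since $c<1$, the first integral is also taken over a fixed bounded set. For $d=1$, $M$ is supported in a strip around the ray $\eta=r\ge0$ and is $O((1+|r|)^{-3/2})$, so it is integrable.

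Both integrands in (12) therefore have integrable majorants independent of $\varepsilon$ and $X$, locally uniformly in $t$.

*The limit.* Suppose that $v=\dot\ell(t)$ exists, and put $h=H(t,\ell(t))$. Then $l_\varepsilon(r)\to vr$. Dominated convergence gives
$$\varepsilon^{1/2}\tau^\varepsilon\to hA_v(X),\qquad\varepsilon^{1/2}(\varphi_t^\varepsilon,\varphi_x^\varepsilon)\to(v,-1)\,hB_v(X),$$
where
$$A_v(X)=\iint_{\eta<X+vr}M,\qquad B_v(X)=\int N(r,X+vr)\,dr.$$

Let $|v|<c$, and put $\rho_v(X)=\int\rho(r,X+vr)\,dr$. For $\zeta>0$, evaluate $\Lambda^+$ at $(s,ik)=(-v\zeta,\zeta)$ and $\Lambda^-$ at $(v\zeta,-\zeta)$. This gives
$$\int e^{-\zeta X}A_v=\frac{\sqrt K\mu(v)}{\sqrt\zeta}\int e^{-\zeta X}\rho_v,\qquad\int e^{\zeta X}B_v=\frac1{\sqrt{K\zeta}\,\mu(-v)}\int e^{\zeta X}\rho_v.$$
With $Y(X)=(\pi X)^{-1/2}1_{X>0}$, it follows that
$$A_v(X)=\sqrt K\mu(v)\,(\rho_v*Y)(X),\qquad B_v(X)=\frac{(\rho_v*Y)(-X)}{\sqrt K\mu(-v)}.$$
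Now $Y*Y=1_{X>0}$, and $\rho_v*\rho_v$ is even with integral $1$. Hence
$$\int A_vB_v\,dX=\frac{\mu(v)}{2\mu(-v)}=g(v).$$
By the same majorants, the left side is continuous as $v\uparrow c$. So the identity also holds for $v=c$.

*Conclusion.* We have shown that, for a.e. $t$ and locally boundedly,
$$\int\tau^\varepsilon\cdot\varphi_t^\varepsilon\,dx\to\dot\ell G,\qquad-\int\theta\,\tau^\varepsilon\cdot\varphi_x^\varepsilon\,dx\to\theta(t,\ell(t),0)\,G.$$
By (11) and Gronwall's inequality, $E^\varepsilon$ is locally bounded uniformly in $\varepsilon$. Thus $u$ has locally bounded energy. By Korn's inequality $u\in H^1$ on bounded time intervals, so $u^\varepsilon\to u$ there in $H^1$. Passing to the limit in (11) proves (1) and (10). ∎

**Corollary 9 (uniform trace estimate).** Let $I$ be a bounded open interval and $f\in C_c^\infty(I\times\mathbb R^2)$. For every $\ell$ as in Lemma 8,
$$\int_I\mathcal G\big(\dot\ell,H[f](t,\ell(t))\big)\,dt\le C\|f\|_{L^2}^2.\tag{13}$$
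The constant depends only on $|I|$, $c_0$ and the material.

*Proof.* By (6), $|P|\le E/c$. Hence $E-c_0P$ is comparable to $E$. By (10),
$$\frac d{dt}(E-c_0P)=-(\dot\ell+c_0)G+(f,u_t-c_0u_x)\le C\|f(t)\|_{L^2}E^{1/2}.$$
Thus $E\le C\|f\|_{L^2}^2$ on $I$. Integrating the equation for $P$ gives (13). ∎

### 3.4 Rough forces

For Borel functions $H:I\times\mathbb R\to\mathbb R^d$ define the seminorm
$$\|H\|_*^2=\sup_{\ell\text{ admissible}}\int_I\mathcal G\big(\dot\ell,H(t,\ell(t))\big)\,dt.$$

**Proposition 10.** Let $f\in L^2(I\times\mathbb R^2)$, with zero data at the left endpoint of $I$. There are a Borel function $H$ and bounded smooth functions $H_n$ with $\|H-H_n\|_*\to0$ such that, for every admissible $\ell$, the conclusions of Theorem 1 hold with $G$ given by (9).

*Proof.* Extend $\ell$ by constants and $f$ by zero.

For uniqueness, take a solution with zero data and zero force. At almost every time it can be continued to $+\infty$ with bounded energy, by Lemma 5(a). Lemma 7 then shows that it vanishes.

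Choose $f_n\in C_c^\infty(I\times\mathbb R^2)$ with $f_n\to f$ and $\sum\|f_{n+1}-f_n\|_{L^2}<\infty$. Put $H_n=H[f_n]$. Let $H=\lim H_n$ where the limit exists, and $H=0$ elsewhere.

By (13), $\sum\|H_{n+1}-H_n\|_*<\infty$. So for each admissible $\ell$, the sequence $H_n(t,\ell(t))$ converges at almost every $t$ with $\dot\ell(t)<c$, and $\|H-H_n\|_*\to0$.

By linearity and Lemma 5(a), the solutions with forces $f_n$ converge to $u$ in the energy norm, uniformly in time. Lemmas 7 and 8 therefore give (1) and (9). They also give (4) for almost every $t$.

Let $\tilde E$ be the continuous function that (4) prescribes for the energy. Weak lower semicontinuity gives $E(t)\le\tilde E(t)$ for every $t$. Restarting at $t$ with Lemma 5(a) and using uniqueness gives $\limsup_{t'\downarrow t}E(t')\le E(t)$. Hence $E=\tilde E$ everywhere. Continuity of $E$, weak continuity and Korn's inequality give strong continuity. ∎

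## 4. Bounded bodies: proof of Theorem 1

**Proposition 11.** Fix a state in $\mathcal X_l\times L^2$ at time $t_0$. There is $\delta>0$, depending only on $l$ and bounded below for $l$ in compact subsets of $(a,b)$, with the following property.

On $[t_0,t_0+\delta]$ there are a Borel function $H$ and bounded smooth functions $H_n$ with $\|H-H_n\|_*\to0$. For every admissible $\ell$ with $\ell(t_0)=l$, the conclusions of Theorem 1 hold on this interval, with $G$ given by (9). The function $H$ does not depend on $\ell$.

*Proof.* All balls are centred at $(l,0)$. Choose $r\le1$ with $B_{4r}\subset\Omega'$, and put $\delta=r/(2c_*)$. Let $\chi\in C_c^\infty(B_{4r})$ equal $1$ on $B_{3r}$.

Let $u^0$ be the solution in $\Omega$ with the tip frozen at $l$. Next solve the frozen whole-plane problem in both time directions, with $\chi$ times the given state as data at $t_0$ and with force $\chi f1_{t>t_0}$. Multiply this solution by a smooth function of time that vanishes near $t_0-1$ and equals $1$ for $t\ge t_0$. Call the result $\tilde u^0$.

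Then $\tilde u^0$ solves the frozen problem on $I=(t_0-1,t_0+\delta)$ with zero data and a force $F\in L^2$. Let $H$ and $H_n$ be given by Proposition 10 for $F$.

Extend $\ell$ by $l$ for $t<t_0$, and let $\tilde u$ be the whole-plane solution with tip $\ell$ and force $F$. The tip stays in $\overline B_{r/2}$. By Lemma 5(b), for $t_0\le t\le t_0+\delta$,
$$\tilde u=\tilde u^0\ \text{ outside }\overline B_r,\qquad u^0=\tilde u^0\ \text{ in }B_{2r}.$$
Thus $u=u^0+\tilde u-\tilde u^0$ equals $\tilde u$ in $B_{2r}$ and equals $u^0$ outside $\overline B_r$. It is a strongly continuous weak solution in $\Omega$.

The energy densities satisfy $e(u)-e(u^0)=e(\tilde u)-e(\tilde u^0)$, and the same relation holds for the power of the forces. This proves (4).

For $\theta$ supported in $B_{2r}$, identity (1) is that of $\tilde u$. If $\theta$ vanishes near the tip, mollifying in $(t,x)$ and testing with $\theta u_x^\varepsilon$ gives $J(\theta)=0$. A partition of unity proves (1).

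Finally, the difference of two solutions in $\Omega$ vanishes outside $\overline B_r$ by Lemma 5(b). Its extension by zero is a whole-plane solution with zero data, so it vanishes. ∎

Finitely many applications of Proposition 11 give uniqueness, continuity and (4) on $[0,T]$. Since $t_0$ is arbitrary, overlapping intervals give (1) on $(0,T)$. This proves Theorem 1. ∎

## 5. The equation of motion: proof of Theorem 2

For $h\in\mathbb R^d$ and $\kappa>0$, put $V(h,\kappa)=0$ if $\frac12|h|^2\le\kappa$. Otherwise let $V(h,\kappa)$ be the unique $v\in(0,c)$ with $\mathcal G(v,h)=\kappa$. Since $g_j'<0$, the implicit function theorem shows that $V$ is locally Lipschitz.

We work on the interval $[t_0,t_0+\delta]$ of Proposition 11, with motions starting at $l$. They stay in $[l,l+c\delta]$, where $\kappa\ge\kappa_0>0$. Write
$$V_H(t,x)=V(H(t,x),\kappa(x)).$$
By (4) and (9):

- Griffith's criterion is equivalent to $\dot\ell=V_H(t,\ell)$ a.e.
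- The balance (2) is equivalent to $\dot\ell\in\{0,V_H(t,\ell)\}$ a.e.

The function $V_H$ need not be continuous in $x$. The next lemma replaces continuity.

**Lemma 12.** Let admissible motions $\ell_n$ converge uniformly to $\ell$, and let $\|\tilde H_n-H\|_*\to0$. Suppose that
$$\dot\ell_n\le\max\{V_{\tilde H_n}(t,\ell_n),V_H(t,\ell_n)\}\quad\text{a.e.}$$
Then $V_{\tilde H_n}(t,\ell_n)\to V_H(t,\ell)$ in $L^1$.

*Proof.* Put $\epsilon_m=\|H-H_m\|_*$ and $Z_{n,\eta}=\{\dot\ell_n>c-\eta\}$.

Given $m$, choose $\eta\in(0,c)$ so small that $\mathcal G(c-\eta,H_m)\le\kappa_0/4$ everywhere. On $Z_{n,\eta}$, the hypothesis shows that $\mathcal G(\dot\ell_n,\tilde H_n)\ge\kappa_0$ or $\mathcal G(\dot\ell_n,H)\ge\kappa_0$, where the functions are evaluated at $(t,\ell_n(t))$. The triangle inequality for $\mathcal G^{1/2}$ gives
$$\mathcal G(\dot\ell_n,\tilde H_n-H_m)+\mathcal G(\dot\ell_n,H-H_m)\ge\kappa_0/4\quad\text{on }Z_{n,\eta}.$$
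Hence $\limsup_n|Z_{n,\eta}|\le8\epsilon_m^2/\kappa_0$. Since $m$ is arbitrary,
$$\lim_{\eta\downarrow0}\limsup_n|Z_{n,\eta}|=0.\tag{14}$$

Let $Z=\{\dot\ell=c\}$. Weak convergence gives $\int_Z(c-\dot\ell_n)\to0$, so $|Z\setminus Z_{n,\eta}|\to0$ for each $\eta$. By (14), $|Z|=0$. Consequently $H_m(t,\ell)\to H(t,\ell)$ in measure.

Off $Z_{n,\eta}$ we have $|h|^2\le C_\eta\,\mathcal G(\dot\ell_n,h)$ for all $h$. Also $H_m(t,\ell_n)\to H_m(t,\ell)$ uniformly as $n\to\infty$. Thus, for $\gamma>0$,
$$\begin{aligned}\limsup_n\big|\{|\tilde H_n(t,\ell_n)-H(t,\ell)|>3\gamma\}\big|\le{}&\limsup_n|Z_{n,\eta}|+C_\eta\gamma^{-2}\epsilon_m^2\\&+\big|\{|H_m-H|(t,\ell)>\gamma\}\big|.\end{aligned}$$
Let $m\to\infty$ and then $\eta\downarrow0$. We obtain $\tilde H_n(t,\ell_n)\to H(t,\ell)$ in measure. The claim follows because $\kappa$ is continuous and $V$ is bounded and continuous. ∎

**The greatest subsolution.** Let $\mathcal S$ be the set of admissible motions with $\ell(t_0)=l$ and $\dot\ell\le V_H(t,\ell)$ a.e. It contains the constant motion and is closed under pointwise maxima. By Arzelà–Ascoli and Lemma 12 with $\tilde H_n=H$, it is compact in the uniform topology. A maximizer $\ell^*$ of $\int\ell\,dt$ over $\mathcal S$ is therefore the greatest element of $\mathcal S$.

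**It solves the ODE.** By Peano's theorem there are solutions of
$$\dot x_n=V_{H_n}(t,\ell_n),\qquad\ell_n=\max\{x_n,\ell^*\},\qquad x_n(t_0)=l.$$
We have $\dot\ell_n=\dot x_n$ where $x_n>\ell^*$, and $\dot\ell_n=\dot\ell^*$ a.e. elsewhere. So $\ell_n$ satisfies the inequality in Lemma 12 with $\tilde H_n=H_n$.

Along a subsequence $x_n\to x$ uniformly, and the lemma gives
$$\dot x=V_H(t,\max\{x,\ell^*\}).$$
On $\{x<\ell^*\}$ this yields $\dot x\ge\dot\ell^*$. Hence $(\ell^*-x)_+$ is nonincreasing, so $x\ge\ell^*$. It follows that $\dot x=V_H(t,x)$. Then $x\in\mathcal S$, and so $x=\ell^*$. Thus $\ell^*$ satisfies (2) and (3).

**Continuation.** Repeat the construction from $t_0+\delta$, and so on. The step length is bounded below while the tip stays away from $b$. The resulting evolution is therefore complete.

**Maximality.** Suppose that a balanced motion agrees with ours up to a time in $[t_0,t_0+\delta)$, where $t_0$ is the start of a step. It has the same state at $t_0$, so its energy release rate is given by the same $H$. Extended by a constant if necessary, it belongs to $\mathcal S$. Hence it lies below $\ell^*$ on that step.

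**Uniqueness.** If two maximal evolutions agree up to some time, each lies below the other just after that time. They therefore agree as long as both exist. If both are complete, their lifespans are equal. ∎

## 6. Regular data: proof of Theorem 3

Waves emitted by the tip can reflect from $\partial\Omega$ and return to it. We must show that no regularity is lost in this process.

### 6.1 Waves emitted by the tip

Work in the whole plane. Let $v=\dot\ell\in H^1(\mathbb R)$ satisfy $0\le v\le c_0$, where $0<c_0<c$. For $m\in L^2(\mathbb R;\mathbb R^d)$ with compact support in a bounded open interval $I$, set
$$w[m]=\mathcal P(\Lambda^-)^{-1}(m\,\delta_\ell),\qquad\delta_\ell=\delta(x-\ell(t)).$$

**Lemma 13.** We have $\|w[m]\|_{L^2(I\times\mathbb R^2)}\le C\|m\|_{L^2}$. If $m\in H^1$, then $\theta w[m]\in H^1$ on each side of $y=0$, for every $\theta\in C_c^\infty(I\times\mathbb R^2)$ that vanishes near the curve $(t,\ell(t),0)$.

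*Proof.* Take $f\in C_c^\infty(I\times\{y\ne0\})$ and put $\check f(t)=f(-t)$. Let $U$ and $\tau_0$ correspond to $\check f$. Green's formula, applied to $U(-t)$ and to mollifications of $\mathcal P\varphi$, gives
$$\langle\mathcal P\varphi,f\rangle=\langle\varphi,\tau_0(-t,x)\rangle.$$
The kernels of $(\Lambda^-)^{-1}$ and $(\Lambda^+)^{-1}$ are mirror images in $x$. Therefore
$$\langle w[m],f\rangle=\int m(t)\cdot H[\check f](-t,\ell(t))\,dt.$$
The curve $t\mapsto\ell(-t)$ has speed in $[-c_0,0]$, where $g_j\ge\frac12$. The $L^2$ bound now follows from (13).

Let $m\in H^1$ and $w_n=w[v^nm]$. Since $\partial_t\delta_\ell=-v\,\partial_x\delta_\ell$,
$$\partial_tw_n=w[(v^nm)']-\partial_xw_{n+1}.\tag{15}$$
The $L^2$ bound gives
$$\|w_n\|+\|w[(v^nm)']\|\le C(n+1)c_0^n.$$

By (7), the jump of $w_n$ is supported in $\overline D$, and its traction $-\Lambda^+(v^nm\delta_\ell)$ is supported in $\overline{D'}$. After mollification in $(t,x)$, their product vanishes on the support of $\theta$ for all small $\varepsilon$, independently of $n$.

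Testing the equation for $w_n^\varepsilon$ with $\theta^2w_n^\varepsilon$ thus produces no boundary term, and gives
$$\iint\Big(2W(\nabla(\theta w_n^\varepsilon))-|(\theta w_n^\varepsilon)_t|^2\Big)=\iint\Big(2W(w_n^\varepsilon\otimes\nabla\theta)-\theta_t^2|w_n^\varepsilon|^2\Big).\tag{16}$$
Put $a_n=\|\theta\,\partial_tw_n^\varepsilon\|$. By (6) and (16),
$$c\,\|\theta\,\partial_xw_n^\varepsilon\|\le a_n+C\|w_n\|.$$
Together with (15), this gives
$$a_n\le C(n+1)c_0^n+a_{n+1}/c,$$
with $C$ independent of $n$ and $\varepsilon$.

For fixed $\varepsilon$ we have $a_n\le C\varepsilon^{-1}c_0^n$, so $c^{-n}a_n\to0$. Iteration yields
$$a_0\le C\sum_{n\ge0}(n+1)(c_0/c)^n,$$
uniformly in $\varepsilon$. Now (16) and Korn's inequality bound $\theta w_0^\varepsilon$ in $H^1$. ∎

### 6.2 Induction in time

Let $(u^i,\ell^i)$, $i=1,2$, satisfy (3) on $[0,T]$. Extend $f$ evenly in time, and extend both evolutions to $[-1,0]$ with the tip frozen at $\ell_0$. By the hypotheses on the data, $u_t$ is itself a strongly continuous finite-energy solution on $[-1,0]$.

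Let $S=[\ell_0,b']\times\{0\}$, with $b'<b$, contain all positions of both tips. Let $S_r$ be its open $r$-neighbourhood. Choose $r\le1$ with $S_{7r}\Subset\Omega'$, and put $\delta=r/(2c_*)$. Consider the statement

> $(\mathrm P_{t_0})$: on $(-1,t_0)\times\big(\Omega\setminus(\overline S_{3r}\cup\Gamma)\big)$ we have $u^1=u^2$ and $u^1_t\in H^1$.

It holds for $t_0=0$. Assuming $(\mathrm P_{t_0})$, we prove the conclusions of the theorem on $[0,t_0]$, and then $(\mathrm P_{\min\{t_0+\delta,T\}})$. This suffices.

**Step 1: a regular whole-plane force.** Use difference quotients in $x$ in the equation $-\operatorname{div}\sigma(\nabla u)=f-u_{tt}$. They show that $u_x$ also belongs to space-time $H^1$, up to the crack faces, over compact subsets of $S_{7r}\setminus\overline S_{3r}$.

Take $\chi=\chi_1(t)\chi_2(z)$. Here $\chi_1$ is smooth, vanishes near $-1$ and equals $1$ for $t\ge-\frac12$, and $\chi_2\in C_c^\infty(S_{6r})$ equals $1$ on $S_{5r}$.

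On the crack faces, $\chi u^i$ has traction $\sigma(u^\pm\otimes\nabla\chi)e_2$. This does not depend on $i$, and it lies in $H^{1/2}$ together with its $t$- and $x$-derivatives.

For a function with zero trace, the traction is an invertible constant matrix times the normal derivative. The trace theorem therefore gives a function $u^\sharp$ with zero trace and the opposite traction, such that $u^\sharp,u_t^\sharp,u_x^\sharp\in H^2$ on each side. To obtain it, extend the traction past $t_0$, apply a lifting that commutes with translations in $(t,x)$, and cut off. We may take $u^\sharp$ supported in $\{t>-1\}\times(S_{7r}\setminus\overline S_{4r})$.

Then $\tilde u^i=\chi u^i+u^\sharp$ solves the whole-plane problem on $(-1,t_0)$ with tip $\ell^i$, zero data and force
$$F=\chi f+[\mathcal L,\chi]u^i+\mathcal Lu^\sharp,\qquad\mathcal Lu=u_{tt}-\operatorname{div}\sigma(\nabla u).$$
The commutator is of first order and involves $u^i$ only for $t\le0$ or in $S_{6r}\setminus S_{5r}$. Hence $F$ does not depend on $i$, and $F,F_t,F_x\in L^2$.

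Extend $F$ with this regularity and with compact time support in $I=(-1,T+1)$. Choose the approximations $F_n$ in Proposition 10 so that $\partial_tF_n$ and $\partial_xF_n$ also converge in $L^2$.

**Step 2: uniqueness for the ODE.** By (13), $\partial_tH_n$ and $\partial_xH_n$ are Cauchy sequences for $\|\cdot\|_*$. Integrating $\partial_tH_n$ along constant curves shows that $H_n\to H$ uniformly. So $H$ is bounded and continuous.

On $[0,t_0]$ both motions solve $\dot\ell=V_H(t,\ell)$. Their speeds are thus bounded by some $c_0\in(0,c)$.

Convex combinations of $\ell^1$ and $\ell^2$ obey the same speed bound. By (13), the functions
$$L_n(t)=\int_0^1\big|\partial_xH_n\big(t,\gamma\ell^1+(1-\gamma)\ell^2\big)\big|\,d\gamma$$
are bounded in $L^2$. Since $V$ and $\kappa$ are locally Lipschitz,
$$|\dot\ell^1-\dot\ell^2|\le C(1+L_n)|\ell^1-\ell^2|+C\|H-H_n\|_\infty.$$
Apply Gronwall's inequality and let $n\to\infty$. We get $\ell^1=\ell^2=:\ell$ on $[0,t_0]$. By Theorem 1, also $u^1=u^2=:u$ there.

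Along any admissible curve with speed at most $c_0$, the time derivative of $H_n(t,\ell(t))$ is bounded in $L^2$. Hence $H(t,\ell(t))\in H^1$, and $v=\dot\ell\in H^1(0,t_0)$.

For $-\frac12<t<0$ we can integrate by parts in time in (1). This shows that $G(t)=\frac12|H(t,\ell_0)|^2$ equals (5) with $u(t)$ and $f(t)-u_{tt}(t)$ in place of $u_0$ and $f_0$. Letting $t\uparrow0$ gives
$$\tfrac12|H(0,\ell_0)|^2=G_0\le\kappa(\ell_0).$$
Thus $v$ has no jump at $0$, and $v\in H^1(-1,t_0)$.

**Step 3: regularity closer to the tip.** For this step only, continue $\ell$ beyond $t_0$ so that $v\in H^1(\mathbb R)$ has compact support in $I$ and $0\le v\le c_0$. Write $\tilde u[F]$ for the whole-plane solution with this tip and force $F$.

Differentiate (8) for the force $F_n$, using $\partial_t1_D=v\delta_\ell$, and let $n\to\infty$. The $L^2$ bound of Lemma 13 justifies the limit, and we obtain
$$\partial_t\tilde u[F]=\tilde u[F_t]+w[m],\qquad m=v\,H(t,\ell(t))\in H^1.$$
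The first term on the right has finite energy. By Lemma 13, the second is in $H^1$ away from the tip.

We have $u=\tilde u[F]$ in $S_{4r}$ for $-\frac12\le t\le t_0$. Combining this with $(\mathrm P_{t_0})$ and the regularity on $[-1,0]$ gives
$$u_t\in H^1\Big((-1,t_0)\times\big(\Omega\setminus(\overline S_r\cup\Gamma)\big)\Big).\tag{17}$$

**Step 4: propagation.** For $|t-t_0|\le\delta$ put
$$\omega=\min\Big\{1,\ r^{-1}\big(\operatorname{dist}(z,S)-r-c_*(t-t_0+\delta)\big)_+\Big\}.$$
This weight vanishes on $S_r$ and equals $1$ outside $S_{3r}$.

Apply Lemma 5(b) to $(u^1(t+h)-u^1(t))/h$, and average over initial times in $(t_0-\delta,t_0-\delta/2)$. By (17), $f_t\in L^2$ and Gronwall's inequality, its energy outside $S_{3r}$ is bounded uniformly in small $h>0$, up to time $\min\{t_0+\delta,T-h\}$.

The same weight applied to $u^1-u^2$ shows that this difference vanishes outside $S_{3r}$ up to time $\min\{t_0+\delta,T\}$. This proves $(\mathrm P_{\min\{t_0+\delta,T\}})$ and completes the induction. ∎

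## 7. Nonuniqueness: proof of Theorem 4

Let $d=1$ and translate so that $\ell_0=0$. We use data supported near the origin. For short times, Lemma 5(b) allows us to work in the whole plane.

First let $u_0=0$ and $u_1\in C_c^\infty(\{y>0\})$. Cutting off the uncracked solution at small negative times realizes these data by a smooth force. Hence (9) holds with
$$\hat H=\frac1{\sqrt2}\int_0^\infty(s+ik)^{-1/2}e^{-\beta y}\,\hat u_1(k,y)\,dy.$$

In polar coordinates $(\varrho,\gamma)$ on $y>0$, the function $(\pi\varrho)^{-1/2}\cos(\gamma/2)e^{-s\varrho}$ solves $\Delta w=s^2w$. Its boundary value is $(\pi x)^{-1/2}e^{-sx}1_{x>0}$. Its Fourier transform in $x$ is therefore $(s+ik)^{-1/2}e^{-\beta y}$. It follows that
$$H(t,x)=\sqrt{\frac t{2\pi}}\int_0^\pi\sin\frac\gamma2\;u_1(x+t\cos\gamma,\,t\sin\gamma)\,d\gamma.\tag{18}$$

Now take $u_1=|z|^{-1/2}\Theta(\arg z)$ near the origin, with $\Theta\in C_c^\infty(0,\pi)$, and cut it off smoothly farther out. Then $u_1\in L^2$.

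Approximate $u_1$ by cutting it off in shrinking discs around $0$. The solutions converge in energy, so (1) passes to the limit. For $x=vt$ with $0\le v<1$, the circle in (18) avoids the origin. Thus (9) and (18) remain valid for the motions $\ell(t)=vt$.

For small $t>0$, formula (18) gives the time-independent value
$$H(t,vt)=\int_0^\pi L_v(\phi)\Theta(\phi)\,d\phi,\qquad L_v(\phi)=\frac{\sin(\gamma/2)}{\sqrt{2\pi|v+e^{i\gamma}|}}\,\frac{d\gamma}{d\phi},$$
where $\phi=\arg(v+e^{i\gamma})$.

The ratio $L_v/L_0$ tends to $(1+v)^{3/2}$ as $\phi\to0$ and to $(1-v)^{1/2}$ as $\phi\to\pi$. So $L_0$ and $L_{1/2}$ are linearly independent, and we can choose $\Theta$ with
$$\int L_0\Theta=0,\qquad g_1(\tfrac12)\Big(\int L_{1/2}\Theta\Big)^2=\kappa.$$
On a short time interval, the motion $\ell\equiv0$ then has $G=0$, and the motion $\ell=t/2$ has $G=\kappa$. Both satisfy (2) and (3). ∎

## References

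1. M. Caponi, Linear hyperbolic systems in domains with growing cracks, *Milan J. Math.* 85 (2017).
2. M. Caponi, I. Lucardesi, E. Tasso, Energy-dissipation balance of a smooth moving crack, arXiv:1905.02498.
3. F. Cianci, Dynamic crack growth in viscoelastic materials with memory, arXiv:2510.20599.
4. G. Dal Maso, C. J. Larsen, Existence for wave equations on domains with arbitrary growing cracks, *Rend. Lincei Mat. Appl.* 22 (2011).
5. G. Dal Maso, C. J. Larsen, R. Toader, Existence for constrained dynamic Griffith fracture with a weak maximal dissipation condition, *J. Mech. Phys. Solids* 95 (2016).
6. G. Dal Maso, C. J. Larsen, R. Toader, Existence for elastodynamic Griffith fracture with a weak maximal dissipation condition, *J. Math. Pures Appl.* 127 (2019).
7. G. Dal Maso, G. Lazzaroni, L. Nardini, Existence and uniqueness of dynamic evolutions for a peeling test in dimension one, *J. Differential Equations* 261 (2016).
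8. G. Dal Maso, I. Lucardesi, The wave equation on domains with cracks growing on a prescribed path: existence, uniqueness, and continuous dependence on the data, *Appl. Math. Res. Express* (2017).
9. J. D. Eshelby, The elastic field of a crack extending non-uniformly under general anti-plane loading, *J. Mech. Phys. Solids* 17 (1969).
10. L. B. Freund, *Dynamic Fracture Mechanics*, Cambridge University Press, 1990.
11. M. A. Herrero, G. E. Oleaga, J. J. L. Velázquez, On the Eshelby–Kostrov property for the wave equation in the plane, *Trans. Amer. Math. Soc.* 358 (2006).
12. B. V. Kostrov, Unsteady propagation of longitudinal shear cracks, *J. Appl. Math. Mech.* 30 (1966); On the crack propagation with variable velocity, *Int. J. Fracture* 11 (1975).
13. C. J. Larsen, Models for dynamic fracture based on Griffith's criterion, in *IUTAM Symposium on Variational Concepts with Applications to the Mechanics of Materials*, Springer, 2010.
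14. S. Nicaise, A.-M. Sändig, Dynamic crack propagation in a 2D elastic body: the out-of-plane case, *J. Math. Anal. Appl.* 329 (2007).
15. F. Riva, L. Nardini, Existence and uniqueness of dynamic evolutions for a one-dimensional debonding model with damping, arXiv:1810.12006.
16. L. I. Slepyan, *Models and Phenomena in Fracture Mechanics*, Springer, 2002.
17. V. S. Vladimirov, *Methods of the Theory of Generalized Functions*, Taylor & Francis, 2002.
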